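\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\title{On lattices with zero Diophantine exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{conjecture*}{Finiteness conjecture}

\renewcommand{\vec}[1]{\mathbf{#1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
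\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\maketitle

\begin{abstract}
We construct infinitely many real biquadratic fields containing complete modules for which Minkowski's bound is sharp up to a common constant. Thus, in dimension four, a compact set of lattices can contain infinitely many compact orbits of the diagonal group. In every dimension we also give an explicit lattice whose norm form decays at a logarithmic rate, which we determine, and whose diagonal orbit is nowhere dense.
\end{abstract}

\section{Norm minima of lattices}

For $\vec x\in\R^d$ and a full-rank lattice $\La$ in $\R^d$, write
\[
|\vec x|=\max_k|x_k|,\qquad
\Pi(\vec x)=\prod_k|x_k|^{1/d},\qquad
\psi_\La(t)=\min_{\substack{\vec x\in\La\\ 0<|\vec x|\leq t}}\Pi(\vec x).
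\]
The regular and the weak uniform Diophantine exponents of $\La$ are the upper and the lower limit of $-\log\psi_\La(t)/\log t$. Each of them takes all values in $[0,+\infty]$, as was shown by Moshchevitin \cite{Mosh} and German \cite{German}, respectively. The oldest questions on products of linear forms, however, concern lattices for which both exponents vanish. In this paper we study two such questions.

\begin{definition}
The \emph{norm minimum} of $\La$ is
\[
N(\La)=(\det\La)^{-1}\inf_{\vec x\in\La\setminus\{\vec 0\}}\Pi(\vec x)^d.
\]
The lattice $\La$ is called \emph{algebraic} if, up to a diagonal transformation, it is the image of a complete module of a totally real number field under the canonical embedding.
\end{definition}

Minkowski's theorem gives $N(\La)\leq1$. Let $\cA$ be the group of positive diagonal matrices of determinant $1$, acting on the space of unimodular lattices. The orbit $\cA\La$ is bounded exactly when $N(\La)>0$, and compact exactly when $\La$ is algebraic. By Mahler's criterion, Conjecture 1.3 of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}, which goes back to Cassels and Swinnerton-Dyer \cite{CSD} and Margulis \cite{Margulis}, reads as follows.

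\begin{conjecture*}
For $d\geq3$ and $c>0$ there are only finitely many compact orbits $\cA\La$ with $N(\La)\geq c$.
\end{conjecture*}

The strongest evidence for it is \cite[Theorem 1.4]{ELMV}, based on \cite{EKL}: such orbits of discriminant at most $D$ have total volume $\ll_{c,\e}D^\e$. In the opposite direction, bounded non-compact orbits were found over function fields by Huang and Shi \cite{HS}, and for symplectic groups by Wang and Wei \cite{WW}. Our main result is that the conjecture fails for $d=4$, even if we count fields instead of orbits.

\begin{theorem}\label{t:fields}
There are a constant $c>0$ and infinitely many real biquadratic fields $E$, each containing a complete module $\mathfrak m$ such that
\[
|N_{E/\Q}(\xi)|\geq c\sqrt{\disc\mathfrak m}\qquad\text{for every nonzero }\xi\in\mathfrak m.
\]
\end{theorem}

As noted in \cite[\S1.3]{ELMV}, the finiteness conjecture follows from the conjecture that every bounded orbit is compact. So the latter cannot hold for $d=4$ either.

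The second question is whether an unbounded orbit must be dense. In general it need not be, see \cite{Shapira}, \cite{Tomanov}, \cite{WW}. One could still expect density under a Diophantine condition, such as a lower bound for $\psi_\La(t)$ by a power of $\log t$. Almost every lattice satisfies a bound of this kind \cite{Skriganov}, whereas, as far as we know, the earlier examples do not. We show that this expectation fails in every dimension.

\begin{theorem}\label{t:exp}
Let $d\geq2$, let $S$ be the matrix of the cyclic shift of coordinates in $\R^d$, and let $\La_d=\exp(S)\Z^d$. Then
\[
\psi_{\La_d}(t)\asymp_d\Big(\frac{\log\log t}{\log t}\Big)^{(d-1)/2}\qquad\text{as }\ t\to\infty.
\]
Every lattice in $\overline{\cA\La_d}\setminus\cA\La_d$ has a nonzero point on a coordinate hyperplane. In particular, $\overline{\cA\La_d}$ has measure zero and is nowhere dense.
\end{theorem}

We do not settle the finiteness conjecture for any $d\neq4$, nor Littlewood's conjecture, and we do not claim that the modules in Theorem \ref{t:fields} are ideals of maximal orders.

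Several ingredients are borrowed. The transport of Section \ref{sec:transport} is a quaternionic form of the zero curvature representation of the Hirota equation, see \cite[Proposition 37]{BMS}. The search for self-similar solutions was suggested by the counterexamples to the $t$-adic Littlewood conjecture \cite{ANL}, \cite{LS}. The lattice $\La_d$ locally resembles the lattices of the polynomials $\prod(x-n_k)-1$ studied in \cite{DS}, and the proof of Lemma \ref{l:burning} adapts Dhar's burning algorithm \cite{Dhar}.

In Section \ref{sec:balanced} we construct a sequence of periodic functions with values in $\Z/3\Z$. Sections \ref{sec:algebra} and \ref{sec:transport} turn each of them into a system of integral quaternions, and Section \ref{sec:lattice} turns this system into a lattice with large norm minimum. Section \ref{sec:exp}, which is independent of the preceding ones, describes the relative minima of $\La_d$. Both theorems are proved in Section \ref{sec:proofs}.

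\section{Balanced functions}\label{sec:balanced}

Let $e_1,e_2$ be the standard basis of $\Z^2$. We call a point of $\Z^2$ \emph{white} if the sum of its coordinates is even, and \emph{black} otherwise. The white points form a lattice $\cW$. For $x\in\Z/3\Z$, let $[x]$ be its representative in $\{-1,0,1\}$. Note that $[-x]=-[x]$.

\begin{definition}
A function $h:\cW\to\Z/3\Z$ is \emph{balanced} if for every $v\in\cW$ we have the equality of integers
\[
\sum_{u=(\pm1,\pm1)}[h(v+u)-h(v)]=0.
\]
\end{definition}

The nine points $0$, $(\pm1,\pm1)$, $\pm2e_1$, $\pm2e_2$ represent $\cW/3\cW$. So, given $h$, we can define a function $h'$ on $\cW$ by
\begin{equation}\label{eq:substitution}
\begin{aligned}
h'(3v)&=h(v), & h'(3v+u)&=-h(v)-h(v+u),\\
h'(3v\pm2e_1)&=h(v)+1,\qquad & h'(3v\pm2e_2)&=h(v)-1,
\end{aligned}
\end{equation}
where $v\in\cW$ and $u=(\pm1,\pm1)$.

\begin{lemma}\label{l:substitution}
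If $h$ is balanced, then so is $h'$.
\end{lemma}

\begin{proof}
Fix $v$ and set $x_u=h(v)-h(v+u)$, so that $h'(3v+u)=h(v)+x_u$. We compute the four differences of $h'$ at a point of each kind.

At $3v$ they are the $x_u$, and $\sum[x_u]=0$ since $h$ is balanced.

Let $u=(\alpha,\beta)$. The neighbours of $3v+u$ are $3v$, $3v+2\alpha e_1$, $3v+2\beta e_2$ and $3(v+u)-u$. The differences are $-x_u$, $1-x_u$, $-1-x_u$ and $0$. The first three exhaust $\Z/3\Z$, so the sum of the representatives is zero.

The neighbours of $3v+2\alpha e_1$ are $3v+u$ and $3(v+u)-2\beta e_2$, where $u=(\alpha,\beta)$, $\beta=\pm1$. The differences are $x_u-1$ and $-x_u-2=-(x_u-1)$, and they cancel in pairs. In the same way, at $3v+2\beta e_2$ we get the pairs $x_u+1$ and $-(x_u+1)$.
\end{proof}

Set $h_0=0$ and $h_{j+1}=h_j'$. Then $h_j$ is balanced and $3^j\cW$-periodic. Set also $x_j(m)=[h_j(m+1,m-1)]$. Induction and \eqref{eq:substitution} give
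\begin{equation}\label{eq:diagonal}
h_j(m,m)=0,\qquad x_{j+1}(3m)=-x_j(m),\qquad x_{j+1}(3m\pm1)=\pm1.
\end{equation}

\section{A quaternion algebra}\label{sec:algebra}

Let $n$ be a large odd integer, to be fixed in Section \ref{sec:lattice}. Set
\[
a=3n^2,\qquad\theta=a+\sqrt{a^2-1},\qquad K=\Q(\theta).
\]
Then $\theta$ is a unit of $K$ with conjugate $\theta^{-1}$. Since $a$ is odd, $\theta^{\pm1}\equiv1\pmod{2\cO_K}$. Let $\cD$ be the quaternion algebra over $K$ with generators $I,J$ and relations
\[
I^2=-3,\qquad J^2=\theta^2+1,\qquad IJ=-JI.
\]
We write $\tr$ and $\nr$ for the reduced trace and norm. We have
\[
\theta^2+1=(\theta+1)^2\,\frac a{a+1}=(\theta+1)^2\,\frac{3n^2}{1+3n^2}\,,
\]
which is a norm from $K(\sqrt{-3})$. Hence $\cD\cong M_2(K)$.

Set $\Omega=(1+I)/2$ and consider the order and the two-sided ideal
\[
\cO=\cO_K[\Omega]\oplus\cO_K[\Omega]J,\qquad \cP=2\cO+J\cO.
\]
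As $J^2\in2\cO_K$, we have $\cP^2\subset2\cO$. Let us call a class in $\cD^\times/K^\times$ \emph{integral} if it contains an element of $\cO$ of norm $\pm1$ or an element of $\cP$ of norm $\pm2$. The integral classes form a group. Indeed, $\cO$ and $\cP$ are stable under quaternion conjugation, and a product of two elements of the second kind is twice an element of the first kind. For rational $b$, set
\[
U_b=\theta+J+bI,\qquad V_b=\theta^{-1}(J-1)+bI.
\]

\begin{lemma}\label{l:integral}
For $b\in\{0,\pm1,\pm\frac12\}$ the classes of $\Omega$, $U_b$, $V_b$ are integral.
\end{lemma}

\begin{proof}
We have $\nr\Omega=1$ and $\nr U_b=\nr V_b=3b^2-1$. So $U_0$, $V_0$, $2U_{\pm1/2}$, $2V_{\pm1/2}$ are elements of $\cO$ of norm $-1$. The elements $U_{\pm1}$, $V_{\pm1}$ have norm $2$, and they lie in $\cP$ because $\theta\equiv\theta^{-1}\equiv I\equiv1\pmod{2\cO}$.
\end{proof}

Now adjoin a central element $i=\sqrt{-1}$, and set in $\cD\otimes_KK(i)$
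\[
A=\theta-i+J,\qquad B=\theta-i+iJ.
\]
Both elements are invertible. For $x\in K(i)$, set
\begin{equation}\label{eq:T}
T_x=\theta-1+J+xI(\theta+1-J).
\end{equation}
We write $\sim$ for equality up to a nonzero central factor.

\begin{lemma}\label{l:identity}
For $b\in\Q$ and $x\in K(i)$ we have
\begin{equation}\label{eq:products}
A(1+ibI)A\sim U_b,\qquad B(1+ibI)B\sim V_b,\qquad A(1+ixI)B\sim T_x,
\end{equation}
\begin{equation}\label{eq:identity}
(1+xI)\,A(1+ixI)B=B(1+ixI)A\,(1+xI).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde A,\tilde B$ be obtained from $A,B$ by changing the sign of $J$, so that $AI=I\tilde A$ and $BI=I\tilde B$. With $\kappa=\theta-i$ we have $J^2=\kappa(\theta+i)$, whence
\begin{align*}
A^2&=2\kappa(\theta+J), & \tilde AA&=-2i\kappa,\\
B^2&=2i\kappa(J-1), & \tilde BB&=2\kappa\theta,\\
AB=BA&=(1+i)\kappa(\theta-1+J), & \tilde AB&=(1-i)\kappa(\theta+1-J),\\
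&& \tilde BA&=(1-i)\kappa(\theta+1+J).
\end{align*}
This gives \eqref{eq:products}. With $r=1+xI$ and $\bar r=1-xI$, it also gives
\begin{align*}
A(1+ixI)B&=(1+i)\kappa(\theta r-\bar r+\bar rJ),\\
B(1+ixI)A&=(1+i)\kappa(\theta r-\bar r+rJ).
\end{align*}
Since $Jr=\bar rJ$, we obtain \eqref{eq:identity}.
\end{proof}

The next lemma will identify the fields in Theorem \ref{t:fields}. We say that a pencil $Z_x=P+xQ$ with $P,Q\in\cD$ has \emph{type} $\tau$ if, identically in $x$,
\[
\tr Z_x=2(\tau-1),\qquad\nr Z_x=2\tau(3x^2-1).
\]
The pencil \eqref{eq:T} has type $\theta$.

\begin{lemma}\label{l:cube}
If $Z_x$ has type $\tau$, then $Z'_x=\frac14Z_1Z_{-x}Z_{-1}$ has type $\tau^3$.
\end{lemma}

\begin{proof}
The formula for the norm follows from $\nr Z_{\pm1}=4\tau$. By assumption, $\tr Q=\tr PQ=0$, $\nr P=-2\tau$ and $Q^2=-6\tau$. Hence $\tr QP^2=0$ and
\[
Z_{-1}Z_1=P^2+6\tau+(PQ-QP).
\]
The product of $PQ-QP$ with $P$ or with $Q$ has trace zero. Therefore
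\[
4\tr Z'_x=\tr P^3+6\tau\tr P=8(\tau-1)^3+24\tau(\tau-1)=8(\tau^3-1).\qedhere
\]
\end{proof}

\section{Transport along $\Z^2$}\label{sec:transport}

Let $h$ be balanced. Then there is an integer-valued function $H$ on the black points such that
\begin{equation}\label{eq:conjugate}
H(w+e')-H(w+e)=[h(w+e+e')-h(w)]
\end{equation}
whenever $w$ is white, $e\in\{\pm e_1,\pm e_2\}$, and $e'$ is $e$ rotated counterclockwise by $\pi/2$. Indeed, the black points form a square grid whose faces are centred at the white points. The two faces adjacent to an edge prescribe the same increment along it. The increments around a face add up to zero since $h$ is balanced.

Set $G(v)=(1+I)^{h(v)}$ for white $v$ and $G(v)=(1+iI)^{H(v)}$ for black $v$, up to central factors. These elements commute. For integer $k$ we have
\begin{equation}\label{eq:powers}
(1+I)^k\sim1+[k]I,\qquad(1+iI)^{\pm1}\sim1\pm iI,\qquad(1+iI)^{\pm2}\sim1\pm\tfrac i2I.
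\end{equation}
To the edges from $v$ to $v+e_1$ and from $v$ to $v+e_2$ we assign, respectively,
\[
G(v)^{-1}A\,G(v+e_1)\qquad\text{and}\qquad G(v)^{-1}B\,G(v+e_2).
\]
Reversed edges get the inverse elements. To a path we assign the product of the elements of its edges, with later edges on the left.

\begin{lemma}\label{l:flat}
Up to a central factor, the element assigned to a path from $v$ to $v'$ depends only on $v$ and $v'$.
\end{lemma}

\begin{proof}
It is enough to compare the two paths of length two from $v$ to $v+e_1+e_2$. Set
\[
y=G(v+e_1)G(v+e_2)^{-1},\qquad z=G(v+e_1+e_2)G(v)^{-1}.
\]
We have to show that $yAzB\sim BzAy$. By \eqref{eq:identity} it suffices to find $x$ with $y\sim1+xI$ and $z\sim1+ixI$. By \eqref{eq:conjugate} and \eqref{eq:powers} we may take $x=[h(v+e_1)-h(v+e_2)]$ if $v$ is black, and $x=-i[h(v+e_1+e_2)-h(v)]$ if $v$ is white.
\end{proof}

Denote this element by $\Psi(v',v)$. Let $w$ be white and $g=\Omega^{h(w)}$. The values of $H$ at two neighbours of $w$ differ by at most $2$. So \eqref{eq:products}, \eqref{eq:conjugate} and \eqref{eq:powers} give
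\begin{equation}\label{eq:steps}
\begin{aligned}
\Psi(w+e_1,w-e_1)&\sim g^{-1}U_b\,g,\\
\Psi(w+e_2,w-e_2)&\sim g^{-1}V_{b'}\,g,\\
\Psi(w+e_1,w-e_2)&\sim g^{-1}T_x\,g,\qquad x=[h(w+e_1-e_2)-h(w)].
\end{aligned}
\end{equation}
Here $b,b'\in\{0,\pm1,\pm\frac12\}$ are determined by the values of $h$ at $w$ and $w+(\pm1,\pm1)$.

Thus for black $v,v'$ we may regard $\Psi(v',v)$ as a class in $\cD^\times/K^\times$. For a given difference $v'-v$ there are finitely many possibilities for this class. If $v'-v\in2\Z^2$, the class is integral by Lemma \ref{l:integral}.

\section{The lattice of a balanced function}\label{sec:lattice}

Let $\sigma_1,\sigma_2$ be the real embeddings of $K$, with $\sigma_1(\theta)=\theta$ and $\sigma_2(\theta)=\theta^{-1}$. Extend them to maps $\cD\to M_2(\R)$ by
\[
\sigma_\nu(I)=\sqrt3\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\sigma_\nu(J)=\sqrt{\sigma_\nu(\theta)^2+1}\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
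\]
Then $\sigma_\nu(\Omega)$ is the rotation by $\pi/3$. For $|b|\leq1$ we have, with absolute constants,
\begin{equation}\label{eq:asymptotics}
\begin{aligned}
\sigma_1(U_b)&=\diag(2\theta,0)+O(1),\qquad & \sigma_1(V_b)&=O(1),\\
\sigma_2(V_b)&=\diag(0,-2\theta)+O(1), & \sigma_2(U_b)&=O(1).
\end{aligned}
\end{equation}
For black $v,v'$, let $\Psi_\nu(v',v)$ be the matrix $\sigma_\nu(\Psi(v',v))$ scaled to have determinant $\pm1$. It is defined up to sign. We write $\|\cdot\|$ for the Euclidean norm.

\begin{lemma}\label{l:lines}
Suppose that $\theta$ exceeds a suitable absolute constant. Let $v$ be black and $\nu\in\{1,2\}$. The vectors $y\in\R^2$ for which $\Psi_\nu(v+2ke_\nu,v)y$ stays bounded as $k\to+\infty$ form a line $\cS_\nu(v)$. Those for which it stays bounded as $k\to-\infty$ form a line $\cU_\nu(v)$. The angle between these lines is at least $\pi/7$, and $\Psi_\nu(v+2e_\nu,v)$ stretches $\cU_\nu(v)$ by a factor $\asymp\theta$. For every black $v'$,
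\begin{equation}\label{eq:equivariance}
\Psi_\nu(v',v)\,\cS_\nu(v)=\cS_\nu(v'),\qquad\Psi_\nu(v',v)\,\cU_\nu(v)=\cU_\nu(v').
\end{equation}
\end{lemma}

\begin{proof}
Set $M_k=\Psi_\nu(v+2(k+1)e_\nu,v+2ke_\nu)$. By \eqref{eq:steps} and \eqref{eq:asymptotics},
\[
M_k=s_kP_k+O(1),\qquad M_k^{-1}=\pm s_k(1-P_k)+O(1),\qquad|s_k|\asymp\theta,
\]
where $P_k$ is the orthogonal projection onto one of three fixed lines making angles $\pi/3$ with each other.

Let $\cC_k=\{y:\|P_ky\|\geq\|y\|/3\}$. The matrix $M_k$ stretches the vectors of $\cC_k$ by factors $\asymp\theta$ and brings them within an angle $O(1/\theta)$ of the image of $P_k$. In particular, $M_k\cC_k\subset\cC_{k+1}$. So the closed cones $M_{-1}\cdots M_{-k}\cC_{-k}$ are nested and contain a common line $\cU$. It lies within an angle $O(1/\theta)$ of the image of $P_{-1}$. Its nonzero vectors shrink by a factor $\asymp\theta$ at each backward step and grow by such a factor at each forward step.

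The same argument for the inverse matrices gives a line $\cS$ with the opposite behaviour, lying within an angle $O(1/\theta)$ of the kernel of $P_0$. This kernel makes an angle of at least $\pi/6$ with the image of $P_{-1}$. Hence $\R^2=\cS\oplus\cU$, and all the assertions except \eqref{eq:equivariance} follow. Finally, by Lemma \ref{l:flat},
\[
\Psi_\nu(v'+2ke_\nu,v')\,\Psi_\nu(v',v)=\pm\Psi_\nu(v'+2ke_\nu,v+2ke_\nu)\,\Psi_\nu(v+2ke_\nu,v).
\]
The first factor on the right takes finitely many values as $k$ varies, which proves \eqref{eq:equivariance}.
\end{proof}

Fix a black point $v_0$. Let $c_\nu(v)$ be the logarithm of the factor by which $\Psi_\nu(v,v_0)$ stretches $\cU_\nu(v_0)$, and let $\vec c(v)=(c_1(v),c_2(v))$.

\begin{lemma}\label{l:dense}
If $\theta$ exceeds a suitable absolute constant, then every point of $\R^2$ is within distance $2\log\theta$ of $\vec c(v)$ for some $v\in v_0+2\Z^2$.
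\end{lemma}

\begin{proof}
Set $\lambda=\log\theta$. By Lemma \ref{l:lines} and \eqref{eq:asymptotics},
\[
\vec c(v\pm2e_\nu)=\vec c(v)\pm\lambda e_\nu+O(1).
\]
Suppose that $\vec c(v)$ is at distance $D>2\lambda$ from the given point. One of the four points $\vec c(v)\pm\lambda e_\nu$ is at distance at most $(D^2-\sqrt2D\lambda+\lambda^2)^{1/2}\leq D-\lambda/3$ from it. So one step reduces the distance by at least $1$, and we can repeat this step until the distance is at most $2\lambda$.
\end{proof}

We now fix $n$ so large that both lemmas apply. Since $\cD\cong M_2(K)$, it has a left module $Y$ of dimension $4$ over $\Q$. Fix an $\cO$-stable full lattice $\cM$ in $Y$. Fix also an isomorphism $Y\otimes_\Q\R\to\R^2\oplus\R^2$, $y\mapsto(y_1,y_2)$, under which $\cD$ acts by $\sigma_1\oplus\sigma_2$. For the rest of this section the constants may depend on these choices, but not on $h$ or $v_0$.

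The set $\cM$ is discrete and invariant under $(y_1,y_2)\mapsto(\theta^ky_1,\theta^{-k}y_2)$, $k\in\Z$. Therefore
\begin{equation}\label{eq:discrete}
\|y_1\|\,\|y_2\|\gg1\qquad\text{for all nonzero }y\in\cM.
\end{equation}
Choose unit vectors $u_\nu\in\cU_\nu(v_0)$, $s_\nu\in\cS_\nu(v_0)$ and define linear forms $\ell_1,\ldots,\ell_4$ by
\[
y_1=\ell_1(y)u_1+\ell_2(y)s_1,\qquad y_2=\ell_3(y)u_2+\ell_4(y)s_2.
\]
Let $\La(h,v_0)$ be the image of $\cM$ under $(\ell_1,\ldots,\ell_4)$.

\begin{lemma}\label{l:minimum}
There is $c>0$ such that $N(\La(h,v_0))\geq c$ for every balanced $h$ and every black $v_0$.
\end{lemma}

\begin{proof}
The bound for the angles in Lemma \ref{l:lines} gives $\det\La(h,v_0)\asymp1$. Since $\Psi_\nu(v,v_0)$ preserves area, the same bound shows that this matrix stretches $s_\nu$ by a factor $\asymp e^{-c_\nu(v)}$.

Let $y\in\cM$ be nonzero and $v\in v_0+2\Z^2$. The class $\Psi(v,v_0)$ contains an element $\gamma\in\cO$ of norm $\pm1$ or $\pm2$. Applying \eqref{eq:discrete} to $\gamma y$, we get
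\[
\big(e^{c_1}|\ell_1(y)|+e^{-c_1}|\ell_2(y)|\big)\big(e^{c_2}|\ell_3(y)|+e^{-c_2}|\ell_4(y)|\big)\gg1
\]
for $(c_1,c_2)=\vec c(v)$. By Lemma \ref{l:dense} this holds, with a smaller constant, for all $(c_1,c_2)\in\R^2$. The infimum of the left-hand side is $4|\ell_1(y)\ell_2(y)\ell_3(y)\ell_4(y)|^{1/2}$, and the lemma follows.
\end{proof}

\section{Relative minima of $\La_d$}\label{sec:exp}

In this section coordinates are indexed by $k=0,\ldots,d-1$, and constants depend only on $d$. The indices of the basis vectors are read modulo $d$, and $S\vec e_k=\vec e_{k+1}$. Note that $\det\exp(S)=1$. For a polynomial $P$, set
\[
L(P)=\sum_{m=0}^\infty\frac{P(m)}{m!}\,\vec e_m.
\]
The map $L$ sends $x(x-1)\cdots(x-k+1)$ to $\exp(S)\vec e_k$ for every $k\geq0$, so $L(\Z[x])=\La_d$.

Let $\cN$ be the set of tuples $\vec n=(n_0,\ldots,n_{d-1})$ of nonnegative integers with $n_k\equiv k\pmod d$. Two tuples are in the same \emph{class} if they differ by a multiple of $\vec d=(d,\ldots,d)$. Set
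\[
F_{\vec n}(x)=\prod_k(x-n_k),\qquad
P_{\vec n}(x)=\prod_k\prod_{\substack{0\leq m<n_k\\ m\equiv k\ (d)}}(x-m),\qquad
L_{\vec n}(Q)=L(P_{\vec n}Q).
\]
Let $\rho_{\vec n}(m)=P_{\vec n}(m)/m!$ for $m\geq0$, and $\rho_{\vec n}(m)=0$ for $m<0$. We have
\[
P_{\vec n+\vec d}(x)=F_{\vec n}(x)P_{\vec n}(x)=x(x-1)\cdots(x-d+1)P_{\vec n}(x-d),
\]
whence
\begin{equation}\label{eq:shift}
F_{\vec n}(m)\rho_{\vec n}(m)=\rho_{\vec n}(m-d),\qquad
L_{\vec n+\vec d}(Q)=L_{\vec n}(F_{\vec n}Q)=L_{\vec n}(Q(x+d)).
\end{equation}
The group $L_{\vec n}(\Z[x])$ can only shrink when the entries of $\vec n$ increase, and by \eqref{eq:shift} it depends only on the class of $\vec n$. So it is always $\La_d$. Division by $F_{\vec n}$ and \eqref{eq:shift} show that the integer polynomials of degree less than $d$ already map onto $\La_d$. Comparing ranks, we see that they map onto it bijectively.

Define the positive quantities
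\[
r_k(\vec n)=|\rho_{\vec n}(n_k)|,\qquad f_k(\vec n)=\prod_{l\neq k}|n_k-n_l|,
\]
\[
\Delta(\vec n)=\prod_{k<l}|n_k-n_l|,\qquad R(\vec n)=\max_{k,l}|n_k-n_l|.
\]
For a set $X$ of indices, let $\vec n^X$ be obtained by adding $d$ to each $n_k$ with $k\in X$. By \eqref{eq:shift},
\begin{equation}\label{eq:move}
\frac{r_k(\vec n^X)}{r_k(\vec n)}=
\begin{cases}
\prod_{l\in X}|n_k-n_l|, & k\notin X,\\[2pt]
\prod_{l\notin X}|n_k+d-n_l|^{-1}, & k\in X.
\end{cases}
\end{equation}
In particular, $r_k(\vec n)$ depends only on the class of $\vec n$. For one-element sets $X$, formula \eqref{eq:move} shows that $\Delta\prod_k r_k$ does not change. Evaluating it at $(0,1,\ldots,d-1)$, we find
\begin{equation}\label{eq:product}
\prod_kr_k(\vec n)=\Delta(\vec n)^{-1}.
\end{equation}
With $R=R(\vec n)$ we also have
\begin{equation}\label{eq:size}
\lfloor R/d\rfloor!\,/\,d!\leq\max_kr_k(\vec n)\leq(R+d)^{R+d}.
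\end{equation}
Indeed, we may assume that the least entry $n_k$ is smaller than $d$. Then all entries are smaller than $R+d$, which gives the upper bound. For the lower bound, note that $P_{\vec n}$ has at least $\lfloor R/d\rfloor$ distinct integer roots greater than $n_k$.

Let $\deg Q<d$. By \eqref{eq:shift}, the $k$-th coordinate of $L_{\vec n}(Q)$ equals
\begin{equation}\label{eq:expansion}
\rho_{\vec n}(n_k)\big(Q(n_k)+\e_k\big),\qquad
\e_k=\sum_{m=1}^\infty\frac{Q(n_k+md)}{F_{\vec n}(n_k+d)\cdots F_{\vec n}(n_k+md)}\,.
\end{equation}
Every factor in the denominators is at least $2$ in absolute value. Hence $L_{\vec n}(1)$ is a nonzero point of $\La_d$ whose $k$-th coordinate is at most $2r_k(\vec n)$ in absolute value. For general $Q$, the partial fraction expansion of $Q/F_{\vec n}$ gives
\begin{equation}\label{eq:error}
|\e_k|\leq2dz,\qquad\text{where}\quad z=\max_l|Q(n_l)|/f_l(\vec n).
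\end{equation}

\begin{lemma}\label{l:burning}
For every $\vec b\in\R^d$ with positive coordinates there are $\vec n\in\cN$ and $\mu\geq\Pi(\vec b)$ such that
\[
\mu\,r_k(\vec n)\leq b_k\leq\mu\,r_k(\vec n)f_k(\vec n)\qquad\text{for all }k.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:size}, the function $\min_kb_k/r_k(\vec n)$ attains its maximum $\mu$, and it does so on finitely many classes. Choose a maximiser for which the set $X_0=\{k:b_k=\mu r_k(\vec n)\}$ has the fewest elements, and fix $k_0\in X_0$. Among the maximisers with this set $X_0$, take $\vec n$ with the largest sum $\sum_l(n_{k_0}-n_l)$.

We claim that for every proper subset $X$ of the indices containing $X_0$ there is $k\notin X$ with
\[
b_k\leq\mu\,r_k(\vec n)\prod_{l\in X}|n_k-n_l|.
\]
Otherwise, by \eqref{eq:move}, the ratios $b_k/r_k(\vec n^X)$ exceed $\mu$ for $k\notin X$ and are at least $b_k/r_k(\vec n)$ for $k\in X$. Then $\vec n^X$ is a maximiser whose set of minimal indices is contained in $X_0$, hence equal to it. Its sum is larger than that of $\vec n$, a contradiction.

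Starting from $X_0$ and applying the claim repeatedly, we obtain an ordering $\prec$ of the indices such that
\[
b_k\leq\mu\,r_k(\vec n)\prod_{l\prec k}|n_k-n_l|\qquad\text{for all }k.
\]
This gives the upper bound for $b_k$. Multiplying these inequalities and using \eqref{eq:product}, we get $\Pi(\vec b)\leq\mu$.
\end{proof}

The next lemma says that, up to bounded factors, every relative minimum of $\La_d$ is one of the points $L_{\vec n}(1)$.

\begin{lemma}\label{l:domination}
For every nonzero $\vec x\in\La_d$ there is $\vec n\in\cN$ such that $|x_k|\gg r_k(\vec n)$ for all $k$.
\end{lemma}

\begin{proof}
Suppose first that for some $\vec n$ and $\delta>0$
\begin{equation}\label{eq:box}
|x_k|\leq\delta\,r_k(\vec n)f_k(\vec n)\qquad\text{for all }k.
\end{equation}
Write $\vec x=L_{\vec n}(Q)$ with $Q\in\Z[x]$, $\deg Q<d$. We claim that $z\ll\delta$ in \eqref{eq:error}. If $R(\vec n)\geq8d$, then $f_k(\vec n)\geq4d$ for all $k$, so \eqref{eq:expansion} and \eqref{eq:error} give $z\leq\delta+z/2$. There are finitely many other classes. For each of them $z$ is a fixed norm of $\vec x$, and the claim follows from the equivalence of norms. Hence $|\e_k|\leq C\delta$ with a constant $C\geq1$.

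If $C\delta\leq1/2$ and none of the integers $Q(n_k)$ is zero, then $|x_k|\geq r_k(\vec n)/2$ for all $k$. If instead $Q(n_l)=0$, set $\vec n'=\vec n^{\{l\}}$. Then $\vec x=L_{\vec n'}\big(Q/(x-n_l)\big)$, and by \eqref{eq:move}
\[
|x_l|\leq C\delta\,r_l(\vec n)=C\delta\,r_l(\vec n')f_l(\vec n'),\qquad
r_k(\vec n)f_k(\vec n)\leq r_k(\vec n')f_k(\vec n')\quad(k\neq l).
\]
So \eqref{eq:box} holds for $\vec n'$ with $C\delta$ in place of $\delta$, and the degree of the polynomial has dropped. This can happen at most $d-1$ times. Thus the conclusion holds whenever \eqref{eq:box} holds with $\delta=\delta_0:=C^{-d}/2$.

In general, apply Lemma \ref{l:burning} with $b_k=|x_k|+\eta$, where $0<\eta<1$. If $\mu\leq\delta_0$ for some $\eta$, we are in the case just treated. Otherwise, for every $\eta$ there is $\vec n$ with $|x_k|+\eta\geq\delta_0r_k(\vec n)$ for all $k$. By \eqref{eq:size} only finitely many classes occur here, and we let $\eta\to0$.
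\end{proof}

\section{Proof of Theorems \ref{t:fields} and \ref{t:exp}}\label{sec:proofs}

\paragraph{Proof of Theorem \ref{t:fields}.}
Take $h=h_j$ and set
\[
m_0=-(3^j-1)/2,\qquad v_0=(m_0,m_0-1),\qquad v_1=v_0+3^j(1,1).
\]
By \eqref{eq:diagonal} and the last line of \eqref{eq:steps},
\[
\Psi(v_1,v_0)\sim\prod_{|m|<3^j/2}T_{x_j(m)},
\]
where $m$ decreases from left to right. For $j\geq1$, group the factors in threes. By \eqref{eq:diagonal} each group has the form $T_1T_{-x}T_{-1}=4T'_x$ with $x=x_{j-1}(m)$. So we get the same product with $j-1$ in place of $j$ and $T'$ in place of $T$. After $j$ such steps, Lemma \ref{l:cube} shows that $\Psi(v_1,v_0)$ is represented by an element $W\in\cD$ with
\[
\tr W=2(\tau-1),\qquad\nr W=-2\tau,\qquad\tau=\theta^{3^j}.
\]
Define integers $a_j$ by $2a_j=\theta^{3^j}+\theta^{-3^j}$. The discriminant of $W$ is
\[
4(\tau^2+1)=4(\tau+1)^2\,\frac{a_j}{a_j+1}\,.
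\]
Hence the algebra $E_j=K[W]$ is obtained from $K$ by adjoining a square root of $a_j(a_j+1)$.

All the $a_j$ are divisible by $3$, and
\[
a_{j+1}=4a_j^3-3a_j=3a_jq_j,\qquad q_j=12(a_j/3)^2-1.
\]
The number $q_j$ is coprime to $6a_j$ and is not a square, being $-1$ modulo $3$. Choose a prime $p_j$ dividing it to an odd power. Then $p_j\nmid a_j$, while $p_j\mid a_k$ for all $k>j$. So the primes $p_j$ are distinct. Moreover, $p_j$ divides $a_{j+1}(a_{j+1}+1)$ to an odd power. Consequently, for all large $j$ the algebra $E_{j+1}$ is a real biquadratic field ramified at $p_j$, and infinitely many different fields occur.

Let $j$ be large. As $v_1-v_0$ is a period of $h_j$, relations \eqref{eq:steps} show that the lines $\cS_\nu$, $\cU_\nu$ at $v_1$ are the same as at $v_0$. By \eqref{eq:equivariance} they are eigenlines of $\sigma_\nu(W)$. Thus each $\ell_k$ is an eigenform for $E_j$, that is,
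\[
\ell_k(\xi y)=\varsigma_k(\xi)\,\ell_k(y),\qquad\xi\in E_j,\ \ y\in Y,
\]
for some real embedding $\varsigma_k$ of $E_j$. Choose a nonzero $y_0\in Y$, so that $Y=E_jy_0$. The four embeddings are distinct because the forms $\ell_k$ are linearly independent. Therefore $\La(h_j,v_0)$ is a diagonal transform of the lattice of the complete module
\[
\mathfrak m_j=\{\xi\in E_j:\xi y_0\in\cM\}.
\]
The norm minimum is invariant under diagonal transformations. So Lemma \ref{l:minimum} gives $|N_{E_j/\Q}(\xi)|\geq c\sqrt{\disc\mathfrak m_j}$ for all nonzero $\xi\in\mathfrak m_j$, with $c$ independent of $j$.\qed

\paragraph{Proof of Theorem \ref{t:exp}.}
Let $t$ be large, $\vec x\in\La_d$ and $0<|\vec x|\leq t$. Take $\vec n$ from Lemma \ref{l:domination}. Then $R(\vec n)\ll\log t/\log\log t$ by \eqref{eq:size}, and by \eqref{eq:product}
\[
\Pi(\vec x)\gg\Delta(\vec n)^{-1/d}\geq R(\vec n)^{-(d-1)/2}.
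\]
This is the lower bound for $\psi_{\La_d}(t)$.

For the upper bound take $n_k=k(1+dq)$, where $q$ is the integer part of $c_0\log t/\log\log t$ and $c_0=c_0(d)>0$ is small. Then $R(\vec n)\asymp q$ and $\Delta(\vec n)\asymp q^{d(d-1)/2}$. By \eqref{eq:size} and \eqref{eq:product}, the point $\vec x=L_{\vec n}(1)$ satisfies $|\vec x|\leq t$ and $\Pi(\vec x)\ll q^{-(d-1)/2}$.

Now let $\La'$ be a lattice outside $\cA\La_d$ which is the limit of lattices $D_j\La_d$ with $D_j\in\cA$. Then $D_j$ leaves every compact subset of $\cA$. Apply Lemma \ref{l:burning} to the vector $\vec b$ of diagonal entries of $D_j^{-1}$, and let $\vec n_j$ be the resulting tuple. Since $\mu\geq\Pi(\vec b)=1$, the nonzero point $\vec y_j=D_jL_{\vec n_j}(1)$ of $D_j\La_d$ satisfies
\[
|\vec y_j|\leq2,\qquad\Pi(\vec y_j)\leq2\Delta(\vec n_j)^{-1/d}\leq2R(\vec n_j)^{-1/d}.
\]
We have $R(\vec n_j)\to\infty$, for otherwise the inequalities of Lemma \ref{l:burning} would bound all the ratios $b_k/b_l$ along a subsequence. Since the lattices $D_j\La_d$ converge, a subsequence of the $\vec y_j$ converges to a nonzero point $\vec y\in\La'$, and $\Pi(\vec y)=0$.

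The lattices with a nonzero point on a coordinate hyperplane form a set of measure zero, and so does the orbit $\cA\La_d$. Hence the closed set $\overline{\cA\La_d}$ has measure zero and is nowhere dense.\qed

\end{document}
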